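\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{notation}{Notation}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{subsection}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}

\title[On the quantization of field-theoretic brackets]{On the quantization of field-theoretic Poisson brackets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that field-theoretic Poisson brackets cannot always be quantized, even on affine space. For every $n$ we construct a polynomial vertex Poisson algebra which has a quantization modulo $\hbar^n$ but none to all orders. We also construct a polynomial Poisson algebra which is not the $C_2$-algebra of any vertex algebra.
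\end{abstract}

\maketitle

\section{Introduction}
Courant algebroids (\cite{LWX}, \cite{B}, \cite{R}) and their higher-dimensional versions (\cite{BR}) encode local Poisson brackets on spaces of fields (\cite{AS}). When the fields live on a curve, such brackets are axiomatized by vertex Poisson algebras, and to quantize one is to deform it to a vertex algebra. For the brackets attached to transitive Courant algebroids the obstruction to quantization is a first Pontryagin class (\cite{GMS}, \cite{B}), which vanishes on affine space. Ordinary Poisson brackets on affine space can always be quantized, by a theorem of M.~Kontsevich \cite{K}. This leads to the basic local question of the subject: does every vertex Poisson algebra which is freely generated by finitely many fields have a quantization?

We show that the answer is negative. For every $m\geqslant 1$ we write down a vertex Poisson algebra $P_m$, freely generated by six fields, which has a quantization modulo $\hbar^{2\lfloor m/3\rfloor+3}$ and has no quantization over $\CC[[\hbar]]$ (Theorem \ref{thm: main}). No homogeneity, equivariance or universality is required of the quantization. Thus Kontsevich's theorem has no analogue for vertex algebras, and local obstructions occur at arbitrarily high order. Our second main result concerns the brackets on arc spaces which come from ordinary Poisson brackets. We give a cubic Poisson structure on $\CC^{10}$ whose algebra of functions is not the $C_2$-algebra of any vertex algebra (Theorem \ref{thm: C2}). The same calculation yields an eight-dimensional Lie algebra with an invariant polynomial which lifts to the center of the affine vertex algebra at no level (Theorem \ref{thm: center}).

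The quantization problem goes back to A.~Beilinson and V.~Drinfeld \cite{BD} and to D.~Tamarkin \cite{T}. D.~Butson and S.~Nair \cite{BN} have developed an order-by-order obstruction theory for it, and have shown that for affine symplectic varieties this theory is controlled by de Rham cohomology. In the three-dimensional field theory of \cite{KZ} the obstructions appear as anomalies, of which those with an odd number of loops vanish (\cite{WW}; see also \cite{GKW}). To our knowledge no freely generated vertex Poisson algebra was previously shown to be obstructed.

Our proofs are direct and do not use these theories. They borrow the coset construction \cite{GKO}, the fact that at the critical level the Sugawara vector transforms as a projective connection (\cite{FF}, \cite{F}), the classical WKB expansion, and the filtration of H.~Li \cite{L2}. The correction to symmetrized Casimir elements which underlies Theorems \ref{thm: C2} and \ref{thm: center} was studied for simple Lie algebras by O.~Yakimova \cite{Y}.

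In Section \ref{section: vpa} we recall vertex Poisson algebras, their quantizations and the $C_2$-algebra.

In Section \ref{section: gradings} we give two ways of replacing an arbitrary quantization by a graded one. They reduce each of our problems to a finite one.

Section \ref{section: conformal} contains the construction of $P_m$ and the proof of Theorem \ref{thm: main}. The Jacobi identity forces the level of an $\slt$ current algebra to be critical, and the anomaly of the Sugawara vector then cannot be cancelled.

In Section \ref{section: poisson} we prove Theorems \ref{thm: C2} and \ref{thm: center}. There a current takes over the role of the Virasoro field.

The proofs of four computational lemmas are collected in Section \ref{section: proofs}.

\subsection{Notation}
The ground field is $\CC$ and all algebras are purely even. We denote by $e,h,f$ the standard basis of $\slt$, and by $(\ ,\ )$ the invariant form with $(h,h)=2$, $(e,f)=1$. We put $H=h^2+4ef$.

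\section{Vertex Poisson algebras}\label{section: vpa}

\subsection{Vertex algebras}
A vertex algebra has a vacuum $\vac$, a translation operator $\partial$ and fields $Y(a,t)=\sum_n a_{(n)}t^{-n-1}$. We write $[a_\lambda b]=\sum_{n\geqslant0}\frac{\lambda^n}{n!}a_{(n)}b$, and say that $a$ and $b$ \emph{commute} if $[a_\lambda b]=0$. We will use the following identities (\cite{Ka}):
\begin{align}
[a_{(m)},b_{(n)}]&=\sum_{j\geqslant0}\binom mj (a_{(j)}b)_{(m+n-j)},\label{commutator}\\
(a_{(m)}b)_{(n)}&=\sum_{j\geqslant0}(-1)^j\binom mj\bigl(a_{(m-j)}b_{(n+j)}-(-1)^m b_{(m+n-j)}a_{(j)}\bigr),\label{iterate}\\
a_{(n)}b&=\sum_{j\geqslant0}(-1)^{n+j+1}\frac{\partial^j}{j!}(b_{(n+j)}a).\label{skew}
\end{align}
A vertex algebra is \emph{graded} if $V=\bigoplus V_\Delta$, $\vac\in V_0$ and $(V_\Delta)_{(n)}V_{\Delta'}\subset V_{\Delta+\Delta'-n-1}$. We call $\Delta$ the \emph{weight}.

Suppose that a finite set of elements, called generators, has been chosen. A \emph{word} is a vector $a^1_{(n_1)}\cdots a^r_{(n_r)}\vac$, where the $a^i$ are generators and $n_i\in\ZZ$. Its \emph{degree} is $\sum(-n_i-1)$. If the generators are assigned weights $\Delta_a$, its \emph{weight} is $\sum(\Delta_{a^i}-n_i-1)$. A \emph{monomial} is a word with all $n_i<0$. It is \emph{ordered} if its factors stand in a fixed order.

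\subsection{Vertex Poisson algebras}
A \emph{vertex Poisson algebra} is a commutative algebra $P$ with a derivation $\partial$ and a bracket $\{\,_\lambda\,\}\colon P\otimes P\to P[\lambda]$ which satisfies
\begin{gather*}
\{\partial a_\lambda b\}=-\lambda\{a_\lambda b\},\qquad \{b_\lambda a\}=-\{a_{-\lambda-\partial}b\},\\
\{a_\lambda bc\}=\{a_\lambda b\}c+b\{a_\lambda c\},\\
\{a_\lambda\{b_\mu c\}\}=\{\{a_\lambda b\}_{\lambda+\mu}c\}+\{b_\mu\{a_\lambda c\}\}.
\end{gather*}
We call $P$ \emph{polynomial} if it is the algebra of polynomials in finitely many generators and their derivatives. In this case a bracket may be prescribed on generators, and it suffices to check skew-symmetry and the Jacobi identity on them (\cite{BDK}).

\begin{example}
Suppose that $\mathcal{Q}$ is a one-dimensional Courant algebroid on an affine variety, in the notation of \cite{BR}. Functions $\phi$ and sections $q$ generate a vertex Poisson algebra with $\partial\phi=\pi^\dagger(d\phi)$, $\{q_\lambda\phi\}=\pi(q)\phi$ and $\{q_{1\,\lambda}\,q_2\}=\{q_1,q_2\}+\lambda\langle q_1,q_2\rangle$ (\cite{B}, \cite{R}). Over a point this is a current algebra.
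\end{example}

\begin{example}
A Poisson bracket on a polynomial algebra $\cA$ defines a polynomial vertex Poisson algebra with the same generators and $\{a_\lambda b\}=\{a,b\}$ for $a,b\in\cA$. It is the algebra of functions on the arc space of $\operatorname{Spec}\cA$.
\end{example}

\begin{definition}\label{def: quantization}
A \emph{quantization of $P$ modulo $\hbar^n$}, $n\geqslant2$, is a vertex algebra $V$ over $\CC[\hbar]/\hbar^n$, free as a module, together with an identification $V/\hbar V=P$ such that
\begin{enumerate}
\item $\vac$, $\partial$ and $a_{(-1)}b$ reduce to the unit, the derivation and the product of $P$;
\item $[a_\lambda b]$ is divisible by $\hbar$, and $\hbar^{-1}[a_\lambda b]$ reduces to the bracket of $P$.
\end{enumerate}
A \emph{quantization of $P$} is a complete torsion-free $\CC[[\hbar]]$-module $V$ with a vacuum and bilinear products $a_{(j)}b$ which make $V/\hbar^nV$ a quantization modulo $\hbar^n$ for every $n\geqslant2$.
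\end{definition}

If $P$ is polynomial, the ordered monomials in arbitrary lifts of the generators form a basis of $V/\hbar^nV$ over $\CC[\hbar]/\hbar^n$, since they do so modulo $\hbar$.

\subsection{The Sugawara vector}
Suppose that $e,h,f$ are \emph{currents of level $k$} in a vertex algebra, i.e.\ $[a_\lambda b]=[a,b]+k\lambda(a,b)\vac$ for $a,b\in\slt$. For currents we write $a_n=a_{(n)}$. Let
\[
S=(h_{-1}^2+2e_{-1}f_{-1}+2f_{-1}e_{-1})\vac .
\]

\begin{lemma}\label{lemma: sugawara}
{~}
\begin{enumerate}
\item $[a_\lambda S]=4(k+2)\lambda a$ for $a\in\slt$.
\item If $[L_\lambda a]=(\partial+\lambda)a$ for $a\in\slt$, then $[L_\lambda S]=(\partial+2\lambda)S+k\lambda^3\vac$.
\end{enumerate}
\end{lemma}
\begin{proof}
See \ref{proof: sugawara}.
\end{proof}

\subsection{The $C_2$-algebra}
Suppose that $V$ is a vertex algebra over $\CC$. Let $F^p=V$ for $p\leqslant0$. For $p>0$ let $F^p$ be the span of the vectors $a^1_{(-n_1-1)}\cdots a^r_{(-n_r-1)}b$ with $a^i,b\in V$, $n_i\geqslant0$ and $\sum n_i\geqslant p$. The \emph{$C_2$-algebra} of $V$ is $R_V=V/F^1$. It is a Poisson algebra with product $a_{(-1)}b$ and bracket $a_{(0)}b$ (\cite{Z}).

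We need two results of \cite{L2}. First,
\begin{equation}\label{Li}
(F^p)_{(n)}F^q\subset F^{p+q-n-1}\qquad\text{for all }p,q,n\in\ZZ .
\end{equation}
Second, $\bigoplus F^p/F^{p+1}$ is a commutative differential algebra generated by $R_V$. Consequently, if the chosen generators lift a set of generators of the algebra $R_V$, then a word of degree $p$ lies in $F^p$, and the ordered monomials of degree $p$ span $F^p/F^{p+1}$.

\section{Gradings}\label{section: gradings}

\subsection{Conformal algebras}
We call a polynomial vertex Poisson algebra \emph{conformal} if its generators $a$ are assigned positive rational weights $\Delta_a$, and one of them, $L$, has weight two and satisfies $\{L_\lambda a\}=(\partial+\Delta_a\lambda)a$ for every generator $a$. Give $\partial$ weight one. Then $P=\bigoplus P_\Delta$ with $P_\Delta$ finite-dimensional, and $\{L_\lambda b\}\equiv(\partial+\Delta\lambda)b$ modulo $\lambda^2$ for $b\in P_\Delta$.

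A quantization of $P$ need not be graded. We show that it can be twisted into one which is. The twist is in the spirit of the $\Delta$-operators of \cite{L1}.

\begin{proposition}\label{prop: graded}
Suppose that a conformal vertex Poisson algebra $P$ has a quantization. Then there is a graded vertex algebra $V=\bigoplus V_\Delta$ over $\CC[[\hbar]]$ such that
\begin{enumerate}
\item $V_\Delta$ is free of finite rank and $V_\Delta/\hbar V_\Delta=P_\Delta$;
\item $V/\hbar^nV$ is a quantization of $P$ modulo $\hbar^n$ for every $n\geqslant2$;
\item $L$ has a lift $\ell\in V_2$ with $\ell_{(0)}=\hbar\partial$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $U$ be a quantization and $\ell$ a lift of $L$. The operators $D=\hbar^{-1}\ell_{(0)}$ and $N=\partial-D$ commute with each other, kill $\vac$, and are derivations of all the products. Moreover $N(U)\subset\hbar U$. Let
\[
Y'(a,t)=Y(e^{-tN}a,t).
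\]
Modulo $\hbar^n$ this is a finite combination of fields of $U$ with polynomial coefficients. Hence the fields $Y'(a,t)$ are mutually local modulo $\hbar^n$. We have $Y'(\vac,t)=\operatorname{id}$, $Y'(a,t)\vac=e^{tD}a$, and
\[
[D,Y'(a,t)]=Y\bigl((\partial-N)e^{-tN}a,t\bigr)=\partial_tY'(a,t).
\]
Thus $Y'$ makes each $U/\hbar^nU$ a vertex algebra with translation operator $D$. The new products are $\sum_{j\geqslant0}\frac{(-1)^j}{j!}(N^ja)_{(i+j)}b$, $i\in\ZZ$. As $N^ja\in\hbar U$ for $j>0$, the pair $(U,Y')$ is again a quantization of $P$.

By \eqref{skew}, $N\ell=\partial r$, where
\[
r=\ell-\frac1{2\hbar}\sum_{j\geqslant1}\frac{(-\partial)^{j-1}}{j!}\,\ell_{(j)}\ell .
\]
Since $\{L_\lambda L\}=(\partial+2\lambda)L$, we have $r\in\hbar U$. With $\rho(t)=\int_0^te^{-sN}r\,ds$,
\[
e^{-tN}(\ell-r)=\ell-(\partial+\partial_t)\rho(t).
\]
Therefore $Y'(\ell-r,t)=Y(\ell,t)-\frac{d}{dt}Y(\rho(t),t)$, and the residue of this field is $\hbar D$. Replacing $Y$ by $Y'$ and $\ell$ by $\ell-r$, we may assume that $\ell_{(0)}=\hbar\partial$.

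Let $E=\hbar^{-1}\ell_{(1)}$. Now \eqref{commutator} gives
\begin{equation}\label{hamiltonian}
E(a_{(i)}b)=(Ea)_{(i)}b+a_{(i)}Eb-(i+1)a_{(i)}b .
\end{equation}
On $\hbar^jU/\hbar^{j+1}U\cong P$ the operator $E$ is the weight operator. Hence $U/\hbar^nU$ is the direct sum of the generalized eigenspaces of $E$. The one with eigenvalue $\Delta$ is a free $\CC[\hbar]/\hbar^n$-module which reduces to $P_\Delta$. Let $V_\Delta\subset U$ be the limit of these modules over $n$. By \eqref{hamiltonian}, $V=\bigoplus V_\Delta$ is a graded vertex algebra, and it satisfies (1) and (2). Since $\partial$ raises weights by one, the component of $\ell$ in $V_2$ satisfies (3).
\end{proof}

\subsection{The weight filtration}
Suppose that $V$ is a vertex algebra over $\CC$ such that $R_V$ is a polynomial algebra in finitely many variables. Take lifts of the variables as generators and assign positive integral weights $\Delta_a$ to them. For $w\in\ZZ$ let
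\[
G^w=F^w+\operatorname{span}\{\text{monomials of weight}\geqslant w\}.
\]
Here $F^w$ may be replaced by $F^M$ for any $M\geqslant w$, because the weight of a monomial is at least its degree. It follows that $G^{w+1}\subset G^w$ and $\partial G^w\subset G^{w+1}$.

\begin{lemma}\label{lemma: filtration}
Suppose that
\begin{equation}\label{hypothesis}
a_{(n)}b\in G^{\Delta_a+\Delta_b-n-1}
\end{equation}
for all generators $a,b$ and all $n\geqslant0$. Then:
\begin{enumerate}
\item $V'=\bigoplus_w G^w/G^{w+1}$ is a graded vertex algebra, spanned by the monomials.
\item There is a linear map $\nu\colon V'\to R_V$ which sends a monomial of degree zero to the product of its factors and kills the other monomials.
\item For generators $a,b$, the element $\nu(a_{(0)}b)$ is the component of $\{a,b\}$ of weight $\Delta_a+\Delta_b-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
See \ref{proof: filtration}.
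\end{proof}

\section{Quantization for conformal algebras}\label{section: conformal}

\subsection{The algebras $P_m$}
Let $m\geqslant1$. Let $P_m$ be the algebra of differential polynomials in six generators
\[
L,\ e,\ h,\ f,\ u,\ v\qquad\text{of weights}\qquad 2,\ 1,\ 1,\ 1,\ m+\tfrac14,\ m+\tfrac34 .
\]
We define
\begin{align*}
\{L_\lambda a\}&=(\partial+\Delta_a\lambda)a&&\text{for every generator }a,\\
\{a_\lambda b\}&=[a,b]&&\text{for }a,b\in\slt,\\
\{u_\lambda v\}&=H^m .
\end{align*}
The brackets of generators which do not follow from these by skew-symmetry are zero.

For triples of generators which do not contain both $u$ and $v$, the Jacobi identity is that of a semidirect product of the Virasoro algebra with a current algebra. For $(a,u,v)$ with $a\neq L$ it holds because $H$ commutes with $a$. For $(L,u,v)$ it holds because $\{L_\lambda H^m\}=(\partial+2m\lambda)H^m$ and $\Delta_u+\Delta_v=2m+1$. Thus $P_m$ is a conformal polynomial vertex Poisson algebra.

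\begin{theorem}\label{thm: main}
For every $m\geqslant1$:
\begin{enumerate}
\item $P_m$ has a quantization modulo $\hbar^{2\lfloor m/3\rfloor+3}$;
\item $P_m$ has no quantization.
\end{enumerate}
\end{theorem}

The first part is proved in \ref{subsection: finite order} and the second in \ref{subsection: obstruction}.

\subsection{Quantization to finite order}\label{subsection: finite order}
Let $Z=\CC[\hbar][s,\partial s,\partial^2s,\ldots]$. Let $\cD_\lambda\colon Z\to Z[\lambda]$ be the $\CC[\hbar]$-linear derivation such that
\[
\cD_\lambda\circ\partial=(\lambda+\partial)\circ\cD_\lambda,\qquad \cD_\lambda s=(\partial+2\lambda)s-2\hbar^2\lambda^3 .
\]

\begin{lemma}\label{lemma: WKB}
If $m\geqslant3j$, there is $\Phi\in Z$ with $\Phi\equiv s^m$ modulo $\hbar$ and $\cD_\lambda\Phi\equiv(\partial+2m\lambda)\Phi$ modulo $\hbar^{2j+2}$.
\end{lemma}
\begin{proof}
See \ref{proof: WKB}.
\end{proof}

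\begin{proof}[Proof of Theorem \ref{thm: main}(1)]
Consider the Lie conformal algebra over $\CC[\hbar]$ with generators $L,e,h,f,u,v,W$, a central element $\vac$, and brackets
\[
[L_\lambda a]=\hbar(\partial+\Delta_a\lambda)a,\qquad [b_\lambda c]=\hbar[b,c]-2\hbar^2\lambda(b,c)\vac,\qquad [u_\lambda v]=\hbar W .
\]
Here $a$ is any generator, $\Delta_W=2m$, $b,c\in\slt$, and the remaining brackets are zero or follow by skew-symmetry. Let $U$ be its enveloping vertex algebra, with $\vac$ identified with the vacuum. By the Poincar\'e--Birkhoff--Witt theorem the ordered monomials form a basis of $U$ over $\CC[\hbar]$.

The elements $e/\hbar$, $h/\hbar$, $f/\hbar$ are currents of level $-2$. Let $S$ be their Sugawara vector and let $s=\hbar^2S\in U$. By Lemma \ref{lemma: sugawara}, $s$ commutes with every generator other than $L$. It generates a commutative subalgebra isomorphic to $Z$, on which $[L_\lambda\ ]$ acts as $\hbar\cD_\lambda$.

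Let $j=\lfloor m/3\rfloor$, let $\Phi$ be as in Lemma \ref{lemma: WKB}, and put $\rho=W-\Phi$ in $\overline U=U/\hbar^{2j+3}U$. Then $\rho$ commutes with itself and with every generator other than $L$, and
\[
[L_\lambda\rho]=\hbar(\partial+2m\lambda)\rho .
\]
So the commutator of $\rho_{(i)}$ with a mode of a generator is a multiple of a mode of $\rho$. If both modes have negative index, then so does the commutator.

The ordered monomials in $\rho,L,e,h,f,u,v$, with the modes of $\rho$ on the left, form a basis of $\overline U$, since they do so modulo $\hbar$. Those which contain $\rho$ span $I=\sum_{i<0}\rho_{(i)}\overline U$. By the above, $I$ is stable under the negative modes of the generators. Moving $\rho_{(i)}$ to the right through a monomial, we see that $I$ contains $\rho_{(i)}\overline U$ for $i\geqslant0$ as well. Hence $I$ is stable under all modes of the generators and under $\partial$, so it is an ideal.

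The quotient $\overline U/I$ is free, with basis the ordered monomials in $L,e,h,f,u,v$. In it $W\equiv H^m$ modulo $\hbar$. Therefore it is a quantization of $P_m$ modulo $\hbar^{2j+3}$.
\end{proof}

\subsection{The obstruction}\label{subsection: obstruction}
Suppose that $P_m$ has a quantization, and let $V$ and $\ell$ be given by Proposition \ref{prop: graded}. We compute in the vertex algebra $V[\hbar^{-1}]$ over $\CC((\hbar))$. The following facts about $P_m$ are read off from the weights of the generators.
\begin{itemize}
\item An element of integral weight at most $2m$ involves neither $u$ nor $v$.
\item The lowest weights which occur in $\frac14+\ZZ$, $\frac34+\ZZ$ and $\frac12+\ZZ$ are $m+\frac14$, $m+\frac34$ and $2m+\frac12$. The corresponding spaces are spanned by $u$, $v$ and $u^2$.
\end{itemize}

\begin{lemma}\label{lemma: normal form}
There are homogeneous elements $e,h,f,L\in\hbar^{-1}V$ and $u,v\in V$ such that $\hbar e$, $\hbar h$, $\hbar f$, $\hbar L$, $u$, $v$ lift the generators of $P_m$ and:
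\begin{enumerate}
\item $e,h,f$ are currents of some level $k\in\CC[[\hbar]]$;
\item $[L_\lambda a]=(\partial+\lambda)a$ for $a\in\slt$, and $[L_\lambda L]=(\partial+2\lambda)L+c\lambda^3\vac$ for some scalar $c$;
\item $u$ and $v$ commute with the currents, and $[u_\lambda u]=0$;
\item $L_{(n)}v=0$ for $n\geqslant2$, and $[L_\lambda u]=(\partial+\delta\lambda)u$ with $\delta\equiv m+\frac14$ modulo $\hbar$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $V_0=\CC[[\hbar]]\vac$. The product $\hbar^{-1}a_{(0)}b$ makes $V_1$ a formal deformation of the Lie algebra $\slt$, and by Whitehead's lemma this deformation is trivial. The invariant form $a_{(1)}b$ on $V_1$ is divisible by $\hbar^2$, since the currents of $P_m$ have level zero. This gives (1).

The zero modes of the currents make each $V_\Delta$ an $\slt$-module. Replace $\ell$ by its projection to the invariants. This preserves the equality $\ell_{(0)}=\hbar\partial$, since $\partial$ commutes with the zero modes. Let $L=\ell/\hbar$. For $a\in\slt$, invariance of $L$ gives $L_{(2)}a=0$, and \eqref{skew} gives
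\[
0=a_{(0)}L=-\partial a+\partial(L_{(1)}a).
\]
The operator $\partial$ is injective in positive weights, as it is so modulo $\hbar$. Hence $L_{(1)}a=a$. Next, $L_{(2)}L=0$ because there are no invariants of weight one. Then \eqref{skew} gives $2\partial L=2L_{(0)}L=\partial(L_{(1)}L)$. This proves (2).

The modules $V_{m+1/4}$ and $V_{m+3/4}$ have rank one, so $\slt$ acts on them trivially. Choose lifts $u$ and $v$ in them, and define $\delta$ by $L_{(1)}u=\delta u$. The remaining products in (3) and (4) vanish because their weights do not occur in $V$.
\end{proof}

\begin{notation}
Let $S$ be the Sugawara vector of these currents. We put
\[
\epsilon=-4\hbar^2(k+2),\qquad T=\hbar^2S+\epsilon L,\qquad W_j=\hbar^{-1}u_{(j)}v\in V_{2m-j}\quad(j\geqslant0),
\]
and $L_n=L_{(n+1)}$, $T_n=T_{(n+1)}$.
\end{notation}

The element $T$ lies in $V_2$ and lifts $H$. By Lemma \ref{lemma: sugawara} it commutes with the currents, hence with $S$. Therefore
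\begin{equation}\label{T brackets}
[T_\lambda T]=\epsilon[L_\lambda T],\qquad [T_\lambda u]=\epsilon[L_\lambda u],\qquad [L_\lambda T]=(\partial+2\lambda)T+c'\lambda^3\vac,
\end{equation}
where $c'=\hbar^2k+\epsilon c$. By \eqref{commutator},
\begin{equation}\label{L u}
[L_n,u_{(j)}]=\bigl((n+1)(\delta-1)-j\bigr)u_{(n+j)} .
\end{equation}

\begin{lemma}\label{lemma: commutant}
Each $W_j$ is a $\CC[[\hbar]]$-linear combination of ordered monomials in $T$. The coefficient $\alpha$ of $T_{-2}^m\vac$ in $W_0$ is invertible.
\end{lemma}
\begin{proof}
Suppose first that $\phi\in P_m$ involves neither $u$ nor $v$ and commutes with $\slt$. Then $\phi$ commutes with $H$. Since $\{H_\lambda L\}=(\partial+2\lambda)H$, this means that
\[
\sum_i\frac{\partial\phi}{\partial(\partial^iL)}\,(\lambda+\partial)^i(\partial+2\lambda)H=0 .
\]
The highest power of $\lambda$ shows that $\phi$ involves no $\partial^iL$. Thus $\phi$ is an $\slt[t]$-invariant polynomial in the $\partial^ie,\partial^ih,\partial^if$. These invariants form the free polynomial algebra on $H,\partial H,\partial^2H,\ldots$ (\cite{RT}; \cite{F}, 3.4).

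By Lemma \ref{lemma: normal form}(3), $W_j$ commutes with the currents. Its reduction modulo $\hbar$ is therefore a differential polynomial in $H$. Subtract the corresponding combination of ordered monomials in $T$ and divide by $\hbar$. The result lies in $V_{2m-j}$ and again commutes with the currents. Iterating, we obtain the first claim. The second follows from $W_0\equiv H^m$ modulo $\hbar$.
\end{proof}

\begin{lemma}\label{lemma: critical}
The level is critical: $k=-2$.
\end{lemma}
\begin{proof}
The modes of $u$ commute with one another, so
\begin{equation}\label{uuv}
u_{(1)}W_0=u_{(0)}W_1 .
\end{equation}
Consider the vectors $T_{-n_1}\cdots T_{-n_r}\partial^iu$ with $n_1\geqslant\cdots\geqslant n_r\geqslant2$. They are linearly independent, since they are so modulo $\hbar$. We call $r$ the length of such a vector.

By \eqref{T brackets} and \eqref{L u}, the commutator of a mode of $T$ with a mode of $u$ is a multiple of a mode of $u$. Let $j\geqslant0$, and move $u_{(j)}$ to the right through an ordered monomial in $T$ with $r$ factors. The result is a combination of the above vectors of length at most $r-1$. All monomials in $W_1$, and all monomials in $W_0$ other than $T_{-2}^m\vac$, have fewer than $m$ factors. They contribute nothing of length $m-1$ to \eqref{uuv}.

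Since $[u_{(1)},T_{-2}]=\epsilon\delta\,u_{(-1)}$, the part of $u_{(1)}T_{-2}^m\vac$ of length $m-1$ is $m\epsilon\delta\,T_{-2}^{m-1}u$. Hence $\alpha m\epsilon\delta=0$, and so $\epsilon=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}(2)]
For $n\geqslant1$ we have $L_nv=0$, so \eqref{L u} gives
\begin{equation}\label{L W}
L_nW_j=\bigl((n+1)(\delta-1)-j\bigr)W_{n+j} .
\end{equation}
The vector $W_{2m-1}$ is an invariant of weight one, hence zero. Therefore
\[
0=L_1W_{2m-1}=(2\delta-2m-1)W_{2m}.
\]
As $2\delta-2m-1\equiv-\frac12$ modulo $\hbar$, we get $W_{2m}=0$. Let $j$ be the largest index with $W_j\neq0$; it exists because $W_0\neq0$. Then $W_j$ has positive weight, and by \eqref{L W} it is annihilated by all $L_n$ with $n\geqslant1$.

By Lemma \ref{lemma: critical} and \eqref{T brackets}, the modes of $T$ commute with one another and $c'=-2\hbar^2$. Thus
\[
[L_n,T_{-i}]=(n+i)T_{n-i}-2\hbar^2(n^3-n)\delta_{n,i},
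\]
where $\delta_{n,i}$ is the Kronecker symbol. By Lemma \ref{lemma: commutant}, $W_j=\Psi\vac$ for a non-constant polynomial $\Psi$ in $T_{-2},T_{-3},\ldots$. Let $n\geqslant2$ be the largest index such that $\Psi$ involves $T_{-n}$. For $i\leqslant n$ the operator $T_{n-i}$ commutes with $\Psi$ and kills $\vac$. Hence
\[
L_nW_j=-2\hbar^2(n^3-n)\,\frac{\partial\Psi}{\partial T_{-n}}\,\vac\neq0 .
\]
This is a contradiction.
\end{proof}

\section{Quantization for Poisson algebras}\label{section: poisson}

\subsection{A cubic Poisson structure}
Let $\g_0$ be the Lie algebra with basis $e,h,f,p,q,z,x$, in which $e,h,f$ span $\slt$ and the other non-zero brackets of basis elements are, up to skew-symmetry,
\begin{gather*}
[h,p]=p,\quad [h,q]=-q,\quad [e,q]=p,\quad [f,p]=q,\quad [p,q]=z,\\
[x,p]=p,\quad [x,q]=q,\quad [x,z]=2z .
\end{gather*}
Let
\[
\Theta=z(h^2+4ef)+2(hpq+eq^2-fp^2)\in\operatorname{Sym}(\g_0).
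\]
Both summands are $\slt$-invariant, and
\[
\{\Theta,p\}=z(2hp+4eq)+2(p^2q-hpz-2eqz-qp^2)=0 .
\]
Hence $\Theta$ commutes with $e,h,f,p,q,z$, while $\{x,\Theta\}=2\Theta$.

Let $\g=\g_0\oplus\CC y$ with $y$ central, and let $\cA=\operatorname{Sym}(\g)[u,v]$. Extend the linear bracket of $\operatorname{Sym}(\g)$ by
\[
\{x,v\}=2v,\qquad\{y,u\}=u,\qquad\{y,v\}=-v,\qquad\{u,v\}=\Theta,
\]
the remaining brackets of $u$ and $v$ with basis elements of $\g$ being zero. Then $\g$ acts on $u$ and $v$ through characters, whose sum is the character through which it acts on $\Theta$. Also $\Theta$ commutes with $u$ and $v$. So the Jacobi identity holds, and $\cA$ is a Poisson algebra of polynomials in ten variables.

\begin{theorem}\label{thm: C2}
There is no vertex algebra $V$ such that $R_V$ is isomorphic to $\cA$ as a Poisson algebra.
\end{theorem}

\begin{remark}
A vertex algebra with a prescribed $C_2$-algebra is called a chiral quantization in \cite{AM}. In Theorem \ref{thm: C2}, $V$ is not assumed to be graded or freely generated, nor is the filtration $F$ assumed to be separated. The theorem makes no claim about quantizations of the arc space of $\cA$ in the sense of Definition \ref{def: quantization}, since these may also deform the bracket of $\cA$ itself.
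\end{remark}

\subsection{Lifts of $\Theta$}
Let $\kappa$ be an invariant symmetric form on $\g_0$. It restricts to $k(\ ,\ )$ on $\slt$ for some $k$. Invariance implies that $\kappa(x,\slt)=0$ and that $p,q,z$ lie in the kernel of $\kappa$. The affine vertex algebra $V^\kappa(\g_0)$ is freely generated by the currents $a\in\g_0$, with
\[
[a_m,b_n]=[a,b]_{m+n}+m\,\kappa(a,b)\,\delta_{m,-n}.
\]
In it we consider the vectors
\begin{align*}
M&=\bigl(\tfrac12h_{-1}(p_{-1}q_{-1}+q_{-1}p_{-1})+e_{-1}q_{-1}^2-f_{-1}p_{-1}^2\bigr)\vac,\\
\Omega&=(p_{-2}q_{-1}-q_{-2}p_{-1})\vac,\\
\Theta_{\alpha,\beta}&=z_{-1}S+2M+\alpha\Omega+\beta z_{-3}\vac\qquad(\alpha,\beta\in\CC).
\end{align*}

\begin{lemma}\label{lemma: modes}
{~}
\begin{enumerate}
\item In the subalgebra generated by $e,h,f,p,q,z$, the $\slt$-invariant vectors on which $x_0$ acts by $2$ are spanned by $z_{-1}\vac$ in weight one, by $z_{-2}\vac$ in weight two, and by $z_{-1}S$, $M$, $\Omega$, $z_{-3}\vac$ in weight three.
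\item The following identities hold:
\begin{align*}
e_1\Theta_{\alpha,\beta}&=(4k+10)\,e_{-1}z_{-1}\vac-(2k+8+\alpha)\,p_{-1}^2\vac,\\
x_1\Theta_{\alpha,\beta}&=(\alpha+2\beta)\,z_{-2}\vac,\\
x_2\Theta_{\alpha,\beta}&=(2\alpha+2\beta)\,z_{-1}\vac .
\end{align*}
\end{enumerate}
\end{lemma}
\begin{proof}
See \ref{proof: modes}.
\end{proof}

Thus $e_1$ annihilates $\Theta_{\alpha,\beta}$ only if $\alpha=-3$, whereas $x_1$ and $x_2$ both annihilate it only if $\alpha=0$. We will show that a chiral quantization of $\cA$ has to reconcile these two conditions.

\subsection{The graded model}
The \emph{charge} of a generator of $\cA$ is the pair of eigenvalues of $\{x,\ \}$ and $\{y,\ \}$ on it. Thus $e,h,f,x,y$ have charge $(0,0)$, and
\[
p,q\colon(1,0),\qquad z\colon(2,0),\qquad u\colon(0,1),\qquad v\colon(2,-1).
\]
The charge of a monomial is the sum of the charges of its factors.

\begin{proposition}\label{prop: model}
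Suppose that $R_V\cong\cA$. Then lifts of the generators can be chosen so that \eqref{hypothesis} holds with weight one for $\g$ and weight two for $u$ and $v$. In the graded vertex algebra $V'$ of Lemma \ref{lemma: filtration} the elements of $\g$ are currents for some invariant form $\kappa$, and
\begin{equation}\label{model brackets}
[a_\lambda u]=\{a,u\},\qquad[a_\lambda v]=\{a,v\}\quad(a\in\g),\qquad[u_\lambda u]=0 .
\end{equation}
\end{proposition}
\begin{proof}
Let $\tilde x,\tilde y$ be any lifts of $x,y$, and let $\xi=\tilde x_{(0)}+\sqrt{-1}\,\tilde y_{(0)}$. This is a derivation of all the products, and it preserves each $F^p$. On $F^p/F^{p+1}$ it multiplies a monomial of charge $(c,c')$ by $c+\sqrt{-1}\,c'$. Hence $V/F^5$ is the sum of the generalized eigenspaces of $\xi$. Choose lifts of the ten generators whose classes in $V/F^5$ are generalized eigenvectors.

By \eqref{Li} and the Leibniz rule, the classes in $V/F^3$ of all monomials, and of the products $a_{(n)}b$ of generators with $0\leqslant n\leqslant2$, are generalized eigenvectors with the expected eigenvalues. We conclude:
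\begin{itemize}
\item[$(*)$] for $0\leqslant n\leqslant2$, the product $a_{(n)}b$ is congruent modulo $F^3$ to a combination of ordered monomials whose charge is the sum of the charges of $a$ and $b$. For $n=0$ the part of degree zero of this combination is given by $\{a,b\}$.
\end{itemize}

Give $\g$ weight one, $v$ weight two, and $u$ weight $d$, where $d=1$ or $d=2$. Condition \eqref{hypothesis} is empty for $n\geqslant3$. By \eqref{skew} it need only be checked for one ordering of each pair of generators. For $a,b\in\g$ it says that $a_{(0)}b\in G^1$, which is true. A monomial whose second charge is $c'>0$ (respectively $-c'<0$) has at least $c'$ factors $u$ (respectively $v$). So $(*)$ implies \eqref{hypothesis} for the pairs $(a,u)$, $(a,v)$ with $a\in\g$, and for $(u,u)$, $(v,v)$. For the remaining pair, $(*)$ gives
\[
u_{(0)}v\in\beta_0\,\partial z+G^3,\qquad u_{(1)}v\in\beta_1z+G^2,\qquad u_{(2)}v\in G^1,
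\]
with constants $\beta_0,\beta_1$ which do not depend on $d$. Hence \eqref{hypothesis} holds for $d=1$, and it holds for $d=2$ provided that $\beta_0=\beta_1=0$.

Suppose that \eqref{hypothesis} holds, for either value of $d$. The map $\nu$ is injective in weights zero and one, so the elements of $\g$ are currents in $V'$. By $(*)$ we have $a_{(0)}u=\{a,u\}$ and $a_{(0)}v=\{a,v\}$ in $V'$. In particular $V'$ is graded by charge, through the action of $x_0$ and $y_0$. The other products in \eqref{model brackets} vanish, because there are no monomials of their weight and charge. Thus \eqref{model brackets} holds. By \eqref{commutator} it implies that, for $n\geqslant1$,
\begin{equation}\label{annihilation}
a_n(u_{(0)}v)=0\quad(a\in\g_0),\qquad y_n(u_{(0)}v)=u_{(n)}v .
\end{equation}

Now take $d=1$. In $V'$ we have $u_{(0)}v=\beta_0z_{-2}\vac$ and $u_{(1)}v=\beta_1z_{-1}\vac$, and $z_{-1}\vac\neq0$. Since $x_1z_{-2}\vac=2z_{-1}\vac$, the first equation in \eqref{annihilation} gives $\beta_0=0$. The second then gives $\beta_1=0$. So we may take $d=2$.
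\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: C2}]
Suppose that $R_V\cong\cA$, and let $V'$ be as in Proposition \ref{prop: model}. The vector $W=u_{(0)}v$ has weight three and charge $(2,0)$. It is $\slt$-invariant and satisfies \eqref{annihilation}, and $\nu(W)=\Theta$.

A monomial of charge $(2,0)$ which involves $u$ or $v$ has weight at least four. So $W$ lies in the image of $V^\kappa(\g)$, and by complete reducibility it is the image of an $\slt$-invariant vector of the same weight and charge. By Lemma \ref{lemma: modes}(1) and the Poincar\'e--Birkhoff--Witt theorem, such vectors are spanned by $z_{-1}S$, $M$, $\Omega$, $z_{-3}\vac$ and the vectors
\[
a_{-1}b_{-1}z_{-1}\vac,\qquad a_{-2}z_{-1}\vac,\qquad b_{-1}z_{-2}\vac\qquad(a,b\in\CC x+\CC y).
\]
The equality $\nu(W)=\Theta$ determines the coefficients of $z_{-1}S$ and $M$, and excludes the first of these three types. Hence
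\[
W=\Theta_{\alpha,\beta}+a_{-2}z_{-1}\vac+b_{-1}z_{-2}\vac
\]
for some $\alpha,\beta\in\CC$ and $a,b\in\CC x+\CC y$.

We have $0=\nu(x_1W)=2bz$, so $b=0$. Next, $0=\nu(z_1W)=[z,a]\,z$, so $a=\gamma y$ with $\gamma\in\CC$. The operator $y_1$ commutes with all the modes which now occur in $W$. Therefore $u_{(1)}v=y_1W=0$, and
\[
u_{(1)}W=u_{(0)}u_{(1)}v=0 .
\]
On the other hand, $u_{(1)}$ commutes with the modes of $\g_0$, and $[u_{(1)},y_{-2}]=-u_{(-1)}$. Thus $\nu(u_{(1)}W)=-\gamma uz$, and $\gamma=0$.

We have shown that $W=\Theta_{\alpha,\beta}$. Since $ez$ and $p^2$ are linearly independent in $\cA$, the equation $e_1W=0$ and Lemma \ref{lemma: modes}(2) give $k=-\frac52$ and $\alpha=-3$. The vectors $z_{-1}\vac$ and $z_{-2}\vac$ are non-zero in $V'$, since $\nu(z_{-1}\vac)=z$ and $x_1z_{-2}\vac=2z_{-1}\vac$. So $x_1W=x_2W=0$ gives $\alpha+2\beta=\alpha+\beta=0$, whence $\alpha=0$. This is a contradiction.
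\end{proof}

\subsection{Centers of affine vertex algebras}
For any Lie algebra, every invariant polynomial is the symbol of a central element of the enveloping algebra. For simple Lie algebras the affine analogue holds at the critical level, by the theorem of B.~Feigin and E.~Frenkel \cite{FF}; see \cite{AP} for an extension to certain non-reductive algebras. We show that it fails in general.

Let $\mathfrak{k}=\g_0\oplus\CC w$, where $[x,w]=-2w$ and $w$ commutes with the other basis elements. The polynomial $w\Theta\in\operatorname{Sym}(\mathfrak{k})$ is invariant.

\begin{theorem}\label{thm: center}
Suppose that $\kappa$ is any invariant symmetric form on $\mathfrak{k}$. Then no central element of $V^\kappa(\mathfrak{k})$ has image $w\Theta$ in the $C_2$-algebra $\operatorname{Sym}(\mathfrak{k})$.
\end{theorem}
\begin{proof}
By $x$-invariance, the only basis element which can pair non-trivially with $w$ is $z$. But $\kappa(w,z)=\kappa([w,p],q)=0$. Hence $V^\kappa(\mathfrak{k})$ is graded by the number of factors $w$, as well as by weight. If a central lift $C$ of $w\Theta$ exists, we may therefore assume that it has weight four and is linear in the modes of $w$.

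Filter $V^\kappa(\mathfrak{k})$ by the number of factors $x_{-i}$. For $n\geqslant0$ the operator $w_n$ lowers this filtration by one, and it acts on leading terms as $2\sum_{i>n}w_{n-i}\,\partial/\partial x_{-i}$. If the leading term of $C$ involved some $x_{-i}$, then for the largest such $i$ we would have $w_{i-1}C\neq0$. So $C$ does not involve $x$.

As $C$ is invariant under $\slt$ and $x_0$, Lemma \ref{lemma: modes}(1) shows that
\[
C=w_{-1}\Theta_{\alpha,\beta}+\gamma\,w_{-2}z_{-2}\vac+\gamma'\,w_{-3}z_{-1}\vac .
\]
The equation $e_1C=0$ gives $\alpha=-3$. On the other hand,
\begin{align*}
x_1C&=(\alpha+2\beta-2\gamma)\,w_{-1}z_{-2}\vac+(2\gamma-2\gamma')\,w_{-2}z_{-1}\vac,\\
x_2C&=(2\alpha+2\beta-2\gamma')\,w_{-1}z_{-1}\vac .
\end{align*}
Both vanish only if $\alpha+2\beta=2\gamma=2\gamma'=2\alpha+2\beta$, which forces $\alpha=0$.
\end{proof}

\section{Proofs}\label{section: proofs}

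\subsection{Lemma \ref{lemma: sugawara}}\label{proof: sugawara}
{~}\\
(1) The vector $S$ is $\slt$-invariant, so $a_0S=0$. The map $a\mapsto a_2S$ is equivariant with values in the multiples of $\vac$, hence zero, and $a_nS=0$ for $n>2$. We have
\[
e_1h_{-1}^2\vac=4e_{-1}\vac,\qquad e_1e_{-1}f_{-1}\vac=k\,e_{-1}\vac,\qquad e_1f_{-1}e_{-1}\vac=(k+2)\,e_{-1}\vac .
\]
Thus $e_1S=4(k+2)e$, and the claim follows by equivariance.

\noindent(2) With $L_n=L_{(n+1)}$ we have $[L_n,a_j]=-j\,a_{n+j}$. Hence $L_{-1}S=\partial S$, $L_0S=2S$, and $L_nS=0$ for $n>2$. Moreover
\[
L_1a_{-1}b_{-1}\vac=[a,b]_{-1}\vac,\qquad L_2a_{-1}b_{-1}\vac=k(a,b)\vac .
\]
Therefore $L_1S=0$ and $L_2S=6k\vac$.

\subsection{Lemma \ref{lemma: filtration}}\label{proof: filtration}
Fix $w$. We first show that every word of weight at least $w$ lies in $G^w$, by descending induction on its degree $d$. If $d\geqslant w$, the word lies in $F^w$.

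In general, consider the effect of exchanging two adjacent factors $a_{(m)}$ and $b_{(n)}$. By \eqref{commutator} the word changes by a finite combination of terms in which these two factors are replaced by $(a_{(j)}b)_{(m+n-j)}$, $j\geqslant0$. By \eqref{hypothesis}, $a_{(j)}b$ is a combination of monomials of weight at least $\Delta_a+\Delta_b-j-1$, plus an element of $F^M$, where $M$ is as large as we please. By \eqref{Li} the latter contributes an element of $F^w$ if $M$ is large. Expand the modes of the monomials by \eqref{iterate}. This produces a finite combination of words of weight at least $w$ and of degree at least $d+j+1$. These lie in $G^w$ by induction.

So the factors may be permuted modulo $G^w$. If some factor has non-negative index, we move it to the right, where it kills $\vac$. Otherwise the word is a monomial and lies in $G^w$ by definition. This completes the induction.

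By \eqref{iterate}, the $n$-th product of monomials of weights $w$ and $w'$ is a combination of words of weight $w+w'-n-1$. By \eqref{Li}, an $n$-th product with one factor in $F^M$ lies in $F^{M-n-1}$. Hence
\[
(G^w)_{(n)}G^{w'}\subset G^{w+w'-n-1}\qquad\text{for all }n\in\ZZ .
\]
The vertex algebra identities therefore pass to $V'$, which proves (1).

The projection $V\to R_V$ sends $G^w$ into the span of the products of variables of weight at least $w$. Define $\nu$ on $G^w/G^{w+1}$ by taking the component of weight exactly $w$. This map has the properties (2) and (3).

\subsection{Lemma \ref{lemma: WKB}}\label{proof: WKB}
Extend $\cD_\lambda$ continuously to $\widehat Z=\CC[s^{\pm1},\partial s,\partial^2s,\ldots][[\hbar]]$. For an invertible $Q\in\widehat Z$ put
\[
g=\partial Q/Q,\qquad \sigma(Q)=\tfrac12\partial g-\tfrac18g^2 .
\]
This is the Schwarzian derivative of $\int\sqrt Q$. The equation
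\[
s=Q-2\hbar^2\sigma(Q)
\]
has a unique solution with $Q\equiv s$ modulo $\hbar$, found by iteration. The assignment $s\mapsto Q$ extends to a continuous automorphism of the differential algebra $\widehat Z$. Hence there is a continuous $\CC[[\hbar]]$-linear derivation $\cD'_\lambda$ with $\cD'_\lambda\circ\partial=(\lambda+\partial)\circ\cD'_\lambda$ and $\cD'_\lambda Q=(\partial+2\lambda)Q$. We compute
\begin{align*}
\cD'_\lambda g&=(\lambda+\partial)g+2\lambda^2,\\
\cD'_\lambda\sigma(Q)&=\tfrac12\bigl((\lambda+\partial)^2g+2\lambda^3\bigr)-\tfrac18\bigl((\partial+2\lambda)g^2+4\lambda^2g\bigr)\\
&=(\partial+2\lambda)\sigma(Q)+\lambda^3 .
\end{align*}
Thus $\cD'_\lambda s=\cD_\lambda s$, so $\cD'_\lambda=\cD_\lambda$. In particular $\cD_\lambda Q^m=(\partial+2m\lambda)Q^m$.

The expression $\sigma(Q)$ is homogeneous of degree zero in $Q$ and contains two derivatives. It follows that $Q^m$ is a series in $\hbar^2$, and that the coefficient of $\hbar^{2i}$ is homogeneous of degree $m-i$ in $s,\partial s,\ldots$ and contains $2i$ derivatives. Each of its terms has at most $2i$ differentiated factors, so $s$ occurs in it with exponent at least $m-3i$. For $i\leqslant j$ this exponent is non-negative. We take for $\Phi$ the sum of the terms of $Q^m$ of order at most $2j$ in $\hbar$.

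\subsection{Lemma \ref{lemma: modes}}\label{proof: modes}
{~}\\
(1) Let $E=\CC p+\CC q$, the standard representation of $\slt$. By the Poincar\'e--Birkhoff--Witt theorem we may count invariants in the symmetric algebra on the negative modes. A monomial on which $x_0$ acts by $2$ contains either one factor $z$ or two factors from $E$, its other factors being from $\slt$.

In weight three the invariants of the first kind are $z_{-3}$, and $z_{-1}$ times the invariant in $\operatorname{Sym}^2(\slt)$. Those of the second kind are the invariant in $\slt\otimes\operatorname{Sym}^2E$ and the invariant in $E_{-2}\otimes E_{-1}$. They are the leading terms of the four listed vectors, which are themselves invariant. In weights one and two the only invariants are $z_{-1}$ and $z_{-2}$.

\noindent(2) Put $\mu=\frac12(p_{-1}q_{-1}+q_{-1}p_{-1})\vac$. We have
\begin{gather*}
e_0\mu=p_{-1}^2\vac,\qquad e_1\mu=0,\qquad e_1q_{-1}^2\vac=z_{-1}\vac,\qquad e_1p_{-1}^2\vac=0,\\
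[e_1,h_{-1}]=-2e_0,\qquad [e_1,f_{-1}]=h_0+k .
\end{gather*}
Therefore
\begin{align*}
e_1M&=-2p_{-1}^2\vac+e_{-1}z_{-1}\vac-(2+k)p_{-1}^2\vac,\\
e_1\Omega&=-p_{-1}^2\vac,\qquad e_1z_{-1}S=4(k+2)\,e_{-1}z_{-1}\vac,\qquad e_1z_{-3}\vac=0 .
\end{align*}
Adding these gives the first identity.

The modes of $x$ commute with those of $\slt$. For $a,b\in E$,
\[
x_1a_{-1}b_{-1}\vac=[a,b]_{-1}\vac,\qquad x_2a_{-1}b_{-1}\vac=0 .
\]
So $x_1$ and $x_2$ kill the symmetric products of two elements of $E$, and hence kill $M$. They also kill $z_{-1}S$. Finally,
\begin{align*}
x_1\Omega&=(p_{-1}q_{-1}-q_{-1}p_{-1})\vac=z_{-2}\vac,& x_1z_{-3}\vac&=2z_{-2}\vac,\\
x_2\Omega&=(p_0q_{-1}-q_0p_{-1})\vac=2z_{-1}\vac,& x_2z_{-3}\vac&=2z_{-1}\vac .
\end{align*}
This gives the other two identities.

\end{document}
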